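\documentclass[10pt]{article}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\proof}{\noindent{\sc Proof: }}
\newcommand{\qed}{\hfill{\sc Q.e.d.}\par\medskip}
\newcommand{\rmks}{\noindent{\sc Remarks:}}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\g}{\mathfrak g}
\newcommand{\p}{\mathfrak p}
\newcommand{\SO}{{\rm SO}}
\newcommand{\SL}{{\rm SL}}
\DeclareMathOperator{\gd}{gd}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}

\begin{document}

\title{Critical exponent and dimension\\ of discrete groups in higher rank}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

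\subsection{Critical exponent}
Let $G$ be a semisimple Lie group with finite center and finitely many components. Let $X$ be its symmetric space and $o$ a point of $X$. The {\em critical exponent} of a discrete subgroup $\Gamma$ of $G$, for a $G$-invariant distance $D$ on $X$, is
$$
\delta_D(\Gamma)=\limsup_{R\to\infty}\frac1R\log\#\{\gamma\in\Gamma:\ D(o,\gamma o)\leqslant R\}.
$$
Two distances will be used. The first is the Riemannian distance $d$ given by the Killing form, whose exponent we denote by $\delta$. The second is defined from the singular values $\sigma_1\geqslant\sigma_2\geqslant\cdots$ by
$$
d_1(o,go)=\sum_{i=1}^q\log\sigma_i(g)\ \text{ in }\SO(p,q),\ p\geqslant q,\qquad
d_1(o,go)=\sum_{i=1}^n|\log\sigma_i(g)|\ \text{ in }\SL(n,\R).
$$
We denote its exponent by $\delta_1$. For $\SO(p,1)$ and $\SL(2,\R)$, the distance $d_1$ is the hyperbolic distance of curvature $-1$.

Suppose $\Gamma$ is torsion free. Its {\em geometric dimension} $\gd(\Gamma)$ is the least dimension of a $K(\Gamma,1)$ complex. It bounds from above the cohomological dimension $\cd(\Gamma)$, as well as the homological dimension.

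Using the natural maps of Besson, Courtois and Gallot \cite{BCG}, Kapovich \cite{Kap} proved that the homological dimension of a Kleinian group, relative to its cusps, is at most $1+\delta_1$. The other rank one groups were studied by Connell, Farb and McReynolds \cite{CFM}. Connell, McReynolds and Wang then introduced a flow and a Morse theory that make sense on any Hadamard manifold \cite{CMW1}, and applied their method in higher rank \cite{CMW2}. Their bounds come from sums of the smallest eigenvalues of the Hessian of a Busemann function. In a singular direction this Hessian has a large kernel, of dimension up to $n(n-1)/2$ for $\SL(n,\R)$, and the estimate for such a direction gives nothing below that dimension, however small the exponent is.

We address here the problem of finding the form that Kapovich's inequality takes in higher rank. The answer is that the constant $1$ is replaced by the real rank. Unless it is stated, no assumption of finite generation, Zariski density, regularity or injectivity radius is made.
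\begin{itemize}
\item {\em A discrete group with small critical exponent has dimension at most the real rank.} For every $G$ there is $\varepsilon>0$ such that $\delta(\Gamma)<\varepsilon$ implies $\gd(\Gamma)\leqslant{\rm rank}_\R\,G$ (Theorem \ref{thm:gap}). A lattice in a maximal split torus shows that the rank cannot be lowered.
\item {\em Every torsion free discrete subgroup of $\SO(p,q)$ or $\SL(n,\R)$ satisfies}
$$\gd(\Gamma)\leqslant r\,(1+2\delta_1(\Gamma)),$$
where $r$ is the real rank (Theorem \ref{thm:sharp}). {\em For Anosov subgroups}, and more generally for undistorted subgroups with rapid decay, this improves to
$$\gd(\Gamma)\leqslant r\,(1+\delta_1(\Gamma)).$$
\item {\em For orthogonal groups these inequalities are sharp in every rank.} The second is an equality for products of hyperbolic lattices of the same dimension. The first is an equality up to an additive $1$ for some solvable groups with arbitrarily large exponent (Section \ref{sec:examples}).
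\item {\em Above the rank, entropy cannot degenerate.} For instance, every anti-de Sitter quasi-Fuchsian subgroup of $\SO(p,2)$ has entropy at least $p/2-1$ (Corollary \ref{cor:entropy}), while for $p=2$ the entropy is known to take arbitrarily small values.
\end{itemize}

As in \cite{CMW1}, we use the logarithm of a Poincar\'e series as a Morse function. The new point is the bound on its index. We do not estimate the terms of the series separately. We show that their Hessians control Lie brackets, and then prove two results on almost commuting families of matrices, Lemmas \ref{lem:commuting} and \ref{lem:trace}.

One question is left open: does Theorem \ref{thm:sharp} hold with the same constants for ${\rm SU}(p,q)$ and ${\rm Sp}(p,q)$?

\tableofcontents

\section{Counting an orbit from an arbitrary point}
In this section and the next, $D$ stands for $d$ or $d_1$. We define the {\em uniform exponent} of $\Gamma$ by
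$$
\delta^\sharp_D(\Gamma)=\limsup_{R\to\infty}\frac1R\log\,\sup_{x\in X}\#A(x,R),\qquad A(x,R)=\{\gamma\in\Gamma:\ D(x,\gamma o)\leqslant R\}.
$$
By the triangle inequality,
\begin{equation}\label{eq:AA}
A(x,R)^{-1}A(x,R)\subset A(o,2R).
\end{equation}
Hence every discrete group satisfies
\begin{equation}\label{eq:double}
\delta_D(\Gamma)\leqslant\delta_D^\sharp(\Gamma)\leqslant2\delta_D(\Gamma).
\end{equation}

Recall that a finitely generated group has {\em rapid decay} if there are constants $C$ and $m$ such that
$$\Vert f*g\Vert_2\leqslant C(1+L)^m\Vert f\Vert_2\Vert g\Vert_2$$
for all finitely supported functions $f$ and $g$, with $f$ supported on elements of word length at most $L$.

\begin{proposition}\label{prop:RD}
If $\Gamma$ has rapid decay and its orbit maps are quasi isometric embeddings, then $\delta_D^\sharp(\Gamma)=\delta_D(\Gamma)$.
\end{proposition}

\proof Let $A=A(x,R)$ be nonempty. Moving $x$ by an element of $\Gamma$ does not change $\#A$, so we may assume $1\in A$. Then $A^{-1}\subset A(o,2R)$ by (\ref{eq:AA}), and the elements of $A^{-1}$ have word length $O(1+R)$. The function $f=1_{A^{-1}}*1_A$ has sum $(\#A)^2$ and is supported in $A(o,2R)$. The Cauchy--Schwarz inequality and rapid decay give
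$$
(\#A)^2\leqslant(\#A(o,2R))^{1/2}\Vert f\Vert_2\leqslant C'(1+R)^m(\#A(o,2R))^{1/2}\,\#A,
$$
where $C'$ does not depend on $x$. Thus $\delta^\sharp_D\leqslant\delta_D$. \qed

\rmks
\begin{itemize}
\item Hyperbolic groups and their direct products have rapid decay \cite{Jol,dlH}.
\item Anosov subgroups are hyperbolic and quasi isometrically embedded \cite{GW}, so the proposition applies to them.
\item For a hyperbolic group, the hypothesis can be read on conjugacy classes. By \cite{DGLM}, the orbit maps are quasi isometric embeddings as soon as the displacement of each element on $X$ is bounded below by an increasing affine function of the least word length of its conjugates.
\end{itemize}

\section{Poincar\'e series as Morse functions}
We call {\em smoothing of $D$} a smooth $G$-invariant function $b$ on $X\times X$ such that $b-D$ is bounded, and such that the differential and the Riemannian Hessian of $b_y=b(\cdot,y)$ are bounded uniformly in $y$. Given $x\in X$, a number $s>0$ and a probability measure $\mu$ on $X$, we consider the quadratic form on $T_xX$
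$$
H_{x,s,\mu}(\xi)=\int_X\left(\nabla^2b_y(\xi,\xi)-s\,db_y(\xi)^2\right)d\mu(y).
$$

The next statement is a variant of the Morse theoretic argument of \cite{CMW1}. The uniform exponent plays the role of the growth condition that is imposed there on a conformal density.

\begin{proposition}\label{prop:morse}
Let $\Gamma$ be discrete and torsion free, let $b$ be a smoothing of $D$, and let $s>\delta^\sharp_D(\Gamma)$. Suppose that, for all $x$ and $\mu$, every subspace of $T_xX$ on which $H_{x,s,\mu}\leqslant0$ has dimension at most $k$. Then $\gd(\Gamma)\leqslant k$.
\end{proposition}

\proof Choose $s'$ with $\delta_D^\sharp<s'<s$. The sum $\sum_\gamma e^{-s'D(x,\gamma o)}$ is bounded independently of $x$. Therefore
\begin{equation}\label{eq:decay}
F(x)=\sum_{\gamma\in\Gamma}e^{-s\,b(x,\gamma o)}\leqslant Ce^{-(s-s')D(x,\Gamma o)},
\end{equation}
and the series converges locally uniformly. The first two derivatives of each term are bounded by a fixed multiple of that term, so $F$ is of class $C^2$. It is also $\Gamma$-invariant. Hence $u=-\log F$ is a $C^2$ function on the aspherical manifold $M=\Gamma\backslash X$. By (\ref{eq:decay}), it is proper and bounded below.

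Let $\mu_x$ be the probability measure that gives the mass $e^{-s\,b(x,\gamma o)}/F(x)$ to the point $\gamma o$. Differentiating twice, we get
$$
\nabla^2u=s\,H_{x,s,\mu_x}+du^2\geqslant s\,H_{x,s,\mu_x}.
$$
So at every point $\nabla^2u$ has at most $k$ nonpositive eigenvalues. This condition is open in the strong $C^2$ topology, in which smooth Morse functions are dense \cite[Chapters 2 and 6]{Hir}. We obtain a smooth Morse function $v$ with $|v-u|<1$, all of whose critical points have index at most $k$. Its sublevel sets are compact. By \cite[Theorem 3.5]{Mil}, $M$ has the homotopy type of a CW complex of dimension at most $k$. \qed

\section{Small exponent implies dimension at most the rank}
This section is devoted to the following result.

\begin{theorem}\label{thm:gap}
Let $G$ be a semisimple Lie group with finite center and finitely many components. There exists $\varepsilon>0$ such that every torsion free discrete subgroup $\Gamma$ of $G$ with $\delta(\Gamma)<\varepsilon$ satisfies
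$$\gd(\Gamma)\leqslant{\rm rank}_\R\,G.$$
\end{theorem}

\rmks
\begin{itemize}
\item Since $\gd(\Gamma)\leqslant\dim X$, it follows that $\gd(\Gamma)\leqslant{\rm rank}_\R\,G+C\delta(\Gamma)$ for every torsion free discrete subgroup, where $C$ depends only on $G$.
\item If $\cd(\Gamma)$ exceeds the rank, then the critical exponent is bounded away from zero on the set of all discrete and faithful representations of $\Gamma$ in $G$.
\item We do not determine the best $\varepsilon$. Explicit values for $\SO(p,q)$ and $\SL(n,\R)$ follow from Theorem \ref{thm:sharp}.
\end{itemize}

\subsection{Almost commuting linear maps}
Let $\g=\mathfrak k\oplus\p$ be a Cartan decomposition of a real semisimple Lie algebra of real rank $r$. We fix a scalar product on $\g$ for which $\mathfrak k$ and $\p$ are orthogonal, $\ad(\mathfrak k)$ is skew symmetric and $\ad(\p)$ is symmetric. Bilinear maps between Euclidean spaces are given their operator norm. It is essential that the next lemma assumes no bound on the maps $\xi$ and $\eta$ themselves.

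\begin{lemma}\label{lem:commuting}
There is a constant $C>0$ with the following property. Let $E$ be a Euclidean space, and let $\xi,\eta:E\to\p$ be linear maps such that
$$
\forall e,f\in E,\qquad \big|[\xi(e),\eta(f)]\big|\leqslant\theta\,|e|\,|f|.
$$
Then the bilinear form $\langle\xi(e),\eta(f)\rangle$ lies within $C\theta$ of a bilinear form of rank at most $r$.
\end{lemma}

\proof We argue by induction on $r$. If $r=0$ then $\p=0$. Assume $r\geqslant1$ and $\xi\neq0$. Replacing $(\xi,\eta)$ by $(\xi/t,t\eta)$ changes neither the hypothesis nor the conclusion, so we may assume that $\xi$ has norm $1$. Choose a unit vector $e_0$ such that $Z=\xi(e_0)$ has norm $1$.

After conjugating both maps by an element of $\exp(\ad\mathfrak k)$, the vector $Z$ lies in a fixed closed Weyl chamber. Some simple restricted root $\alpha_0$ then satisfies $\alpha_0(Z)\geqslant c_0$, where $c_0>0$ does not depend on $Z$. Let $\mathfrak l$ be the Levi subalgebra whose roots are those that do not involve $\alpha_0$, and let $\pi$ be the orthogonal projection onto $\mathfrak l$. It preserves $\p$ and commutes with $\ad(\mathfrak l)$.

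Every positive root $\alpha$ that is not a root of $\mathfrak l$ satisfies $\alpha(Z)\geqslant c_0$. Decomposing $\eta(f)$ along the root spaces, we find
$$
|\eta(f)-\pi\eta(f)|\leqslant c_0^{-1}\big|[Z,\eta(f)]\big|\leqslant c_0^{-1}\theta\,|f|.
$$
As $\xi$ has norm $1$, replacing $\eta$ by $\pi\eta$ changes both $\langle\xi,\eta\rangle$ and $[\xi,\eta]$ by $O(\theta)$. Moreover
$$
\langle\pi\xi(e),\pi\eta(f)\rangle=\langle\xi(e),\pi\eta(f)\rangle,\qquad
[\pi\xi(e),\pi\eta(f)]=\pi[\xi(e),\pi\eta(f)].
$$
Thus $\langle\pi\xi,\pi\eta\rangle$ is within $O(\theta)$ of $\langle\xi,\eta\rangle$, and $[\pi\xi,\pi\eta]$ has norm $O(\theta)$.

The algebra $\mathfrak l$ is the orthogonal sum of its center $\mathfrak z$ and of a semisimple algebra $\mathfrak l'$ of real rank $r-1$, and $\mathfrak z\cap\p$ is a line. Let $\xi'$ and $\eta'$ be the components of $\pi\xi$ and $\pi\eta$ in $\mathfrak l'$. Then $[\xi',\eta']=[\pi\xi,\pi\eta]$, and the form $\langle\pi\xi,\pi\eta\rangle-\langle\xi',\eta'\rangle$ has rank at most one. By induction, $\langle\xi',\eta'\rangle$ is within $O(\theta)$ of a form of rank at most $r-1$. There are only $r$ possibilities for $\mathfrak l$, so all constants are uniform. \qed

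\subsection{The Hessian of the distance controls brackets}
Let $b=\sqrt{1+d^2}$. Given $x\in X$, we identify $T_xX$ with the space $\p$ of the Cartan decomposition at $x$, and we use the scalar product on $\g$ given by the Killing form and the Cartan involution.

\begin{lemma}\label{lem:hessian}
The function $b$ is a smoothing of $d$. There is $c>0$ such that, for all $x$ and $y$, the vector $Y\in T_xX$ defined by $db_y=-\langle Y,\cdot\rangle$ satisfies
$$
\forall \xi\in T_xX\setminus\{0\},\qquad\nabla^2b_y(\xi,\xi)>c\,\big|[Y,\xi]\big|^2.
$$
\end{lemma}

\proof The function $b$ is smooth because $d^2$ is. Write $y=\exp_xZ$, and abbreviate $b(x,y)$ to $b$. Then $Y=Z/b$, so $|Y|<1$. Decompose $\xi=\sum_t\xi_t$, where $(\ad Z)^2\xi_t=t^2\xi_t$ and $0\leqslant t\leqslant|Z|\leqslant b$. The Jacobi equation gives the classical value $\sum_t t\coth t\,|\xi_t|^2$ for the Hessian of $\frac12d(\cdot,y)^2$. Hence
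$$
\nabla^2b_y(\xi,\xi)=\frac1b\Big(\sum_t t\coth t\,|\xi_t|^2-\langle Y,\xi\rangle^2\Big)>\frac1b\sum_t(t\coth t-1)|\xi_t|^2.
$$
Since $t\coth t\leqslant1+t\leqslant2b$, the Hessian is bounded. The function $(1+t)(t\coth t-1)/t^2$ is positive on $(0,\infty)$ and has positive limits at both ends. It is therefore at least $2c$ for some $c>0$. It follows that the right hand side is at least $c\,b^{-2}\sum_tt^2|\xi_t|^2=c\,|[Y,\xi]|^2$. \qed

\subsection{Proof of Theorem \ref{thm:gap}}
Let $C$ and $c$ be given by Lemmas \ref{lem:commuting} and \ref{lem:hessian}, and set $\varepsilon=c/(2C^2)$. If $\delta(\Gamma)<\varepsilon$, then by (\ref{eq:double}) we can choose $s$ with $\delta_d^\sharp(\Gamma)<s<c/C^2$.

Let $E$ be a subspace of $T_xX$ on which $H_{x,s,\mu}\leqslant0$. We view $Y$ as a function of $y$. By Lemma \ref{lem:hessian}, every nonzero $e\in E$ satisfies
\begin{equation}\label{eq:small}
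c\int\big|[e,Y]\big|^2d\mu<s\int\langle e,Y\rangle^2d\mu.
\end{equation}
In particular the form $V(e,f)=\int\langle e,Y\rangle\langle f,Y\rangle\,d\mu$ is positive definite on $E$. We take it as the Euclidean structure of $E$, and we define
$$
\xi(e)=e,\qquad\eta(f)=\int\langle f,Y\rangle\,Y\,d\mu.
$$
Then $\langle\xi(e),\eta(f)\rangle=V(e,f)$. By the Cauchy--Schwarz inequality and (\ref{eq:small}),
$$
\big|[\xi(e),\eta(f)]\big|^2\leqslant V(f,f)\int\big|[e,Y]\big|^2d\mu\leqslant\frac sc\,V(e,e)\,V(f,f).
$$
By Lemma \ref{lem:commuting}, the scalar product $V$ is within $C\sqrt{s/c}<1$ of a form of rank at most $r={\rm rank}_\R\,G$. A form at distance less than $1$ from the scalar product is nondegenerate. Hence $\dim E\leqslant r$, and Proposition \ref{prop:morse} gives $\gd(\Gamma)\leqslant r$. \qed

\section{Subgroups of orthogonal and special linear groups}
For these two families we obtain explicit inequalities, valid for every value of the exponent. We write $\delta_1^\sharp$ for the uniform exponent of $d_1$.

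\begin{theorem}\label{thm:sharp}
Let $G=\SO(p,q)$ with $p\geqslant q$ and $r=q$, or $G=\SL(n,\R)$ and $r=n-1$. Every torsion free discrete subgroup $\Gamma$ of $G$ satisfies
$$
\gd(\Gamma)\leqslant r\,(1+\delta_1^\sharp(\Gamma))\leqslant r\,(1+2\delta_1(\Gamma)).
$$
If moreover $\Gamma$ has rapid decay and is quasi isometrically embedded, for instance if it is Anosov, then
$$
\gd(\Gamma)\leqslant r\,(1+\delta_1(\Gamma)).
$$
\end{theorem}

\rmks
\begin{itemize}
\item In particular $\gd(\Gamma)\leqslant r$ as soon as $\delta_1(\Gamma)<1/(2r)$.
\item The groups ${\rm SU}(p,q)$ and ${\rm Sp}(p,q)$ embed in $\SO(mp,mq)$, with $m=2$ and $m=4$. If $d_1$ is defined for them by the $q$ largest singular values over $\mathbb C$ or $\mathbb H$, the embedding multiplies it by $m$. We get $\gd(\Gamma)\leqslant q\,(m+\delta_1^\sharp(\Gamma))$.
\end{itemize}

\subsection{A trace inequality}
We give real matrices the scalar product $\langle\xi,Y\rangle=\tr(Y^T\xi)$. Let $\nu$ be a finite measure with bounded support on the space of $p\times q$ matrices. We attach to it two nonnegative quadratic forms on that space,
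$$
V(\xi)=\int\langle\xi,Y\rangle^2d\nu(Y),\qquad N(\xi)=\frac12\int\big|\xi Y^T-Y\xi^T\big|^2d\nu(Y).
$$

\begin{lemma}\label{lem:trace}
If $\xi_1,\ldots,\xi_k$ are orthonormal for $V+N$, then
$$\sum_{a=1}^kV(\xi_a)\leqslant q.$$
\end{lemma}

Clifford multiplication writes the integrand of $V+N$ as the squared norm of a single product. The proof then ends with a trace computation of the kind used by Gill and Massar in quantum estimation \cite{GM}.
\medskip

\proof Let $S$ be the exterior algebra of $\R^p$, of dimension $2^p$. Let $c_i$ be the sum of the exterior and interior products by the $i$-th basis vector. The operators $c_i$ are symmetric, they anticommute, and $c_i^2=1$. For linear maps $A,A'$ from $S$ to a Euclidean space, we set
$$(A,A')=2^{-p}\tr(A^TA'),\qquad\Vert A\Vert^2=(A,A).$$
The identity and the products $c_ic_j$, for $i<j$, form an orthonormal family in ${\rm End}(S)$.

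To a $p\times q$ matrix $\xi$ we associate the map $\widehat\xi:S\to S^q$ whose $l$-th component is $\sum_i\xi_{il}c_i$. Then
$$
\widehat\xi^{\,T}\widehat Y=\sum_{i,j}(\xi Y^T)_{ij}\,c_ic_j=\langle\xi,Y\rangle\,{\rm Id}+\sum_{i<j}(\xi Y^T-Y\xi^T)_{ij}\,c_ic_j.
$$
Taking the trace and the norm, we obtain
\begin{equation}\label{eq:clifford}
(\widehat\xi,\widehat Y)=\langle\xi,Y\rangle,\qquad
\Vert\widehat\xi^{\,T}\widehat Y\Vert^2=\langle\xi,Y\rangle^2+\frac12\big|\xi Y^T-Y\xi^T\big|^2.
\end{equation}

Consider the nonnegative symmetric operator $B=\int\widehat Y\widehat Y^Td\nu$ on $S^q$. Integrating the second identity of (\ref{eq:clifford}) gives
$$
(V+N)(\xi)=2^{-p}\tr(\widehat\xi^{\,T}B\,\widehat\xi\,)=\Vert B^{1/2}\widehat\xi\,\Vert^2.
$$
So the maps $B^{1/2}\widehat\xi_a$ are orthonormal.

For $\nu$-almost every $Y$, the map $\widehat Y^T$ vanishes on the kernel of $B$, that is, $\widehat Y$ takes its values in the image of $B$. Let $B^{-1}$ denote the inverse of $B$ on this image, extended by zero on the kernel. The first identity of (\ref{eq:clifford}) and Bessel's inequality give, almost everywhere,
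$$
\sum_a\langle\xi_a,Y\rangle^2=\sum_a\big(B^{1/2}\widehat\xi_a,B^{-1/2}\widehat Y\big)^2\leqslant\Vert B^{-1/2}\widehat Y\Vert^2=2^{-p}\tr(B^{-1}\widehat Y\widehat Y^T).
$$
After integration, $\sum_aV(\xi_a)\leqslant2^{-p}\,{\rm rank}(B)\leqslant2^{-p}\dim S^q=q$. \qed

For symmetric matrices of trace zero we gain one unit.

\begin{lemma}\label{lem:traceless}
Suppose that $p=q=n$ and that $\nu$ is supported on symmetric matrices. If $\xi_1,\ldots,\xi_k$ are symmetric, have trace zero, and are orthonormal for $V+N$, then $\sum_aV(\xi_a)\leqslant n-1$.
\end{lemma}

\proof For symmetric matrices, $\xi Y^T-Y\xi^T=[\xi,Y]$. Let $\nu'$ be the image of $\nu$ under $Y\mapsto Y-\frac1n\tr(Y)I$, plus the Dirac mass at the identity matrix $I$. Let $V'$ and $N'$ be the forms attached to $\nu'$. If $\xi$ is symmetric of trace zero, then
$$
V'(\xi+tI)=V(\xi)+n^2t^2,\qquad N'(\xi+tI)=N(\xi).
$$
Hence $\xi_1,\ldots,\xi_k,I/n$ are orthonormal for $V'+N'$, and $V'(I/n)=1$. We conclude by Lemma \ref{lem:trace}. \qed

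\subsection{A smoothing of the distance $d_1$}
The symmetric space of $\SO(p,q)$ is the space of negative definite $q$-planes of $\R^{p,q}$. Such a plane is the graph of a $p\times q$ matrix of operator norm less than $1$, and we take $o=0$. The tangent space at $o$ is the space of all $p\times q$ matrices. The geodesic with initial velocity $\xi$ is
$$
Z(t)=\exp\left(t\begin{pmatrix}0&\xi\\ \xi^T&0\end{pmatrix}\right)\cdot o=t\xi+O(t^3).
$$
The matrix $Z(t)$ is obtained by applying $\tanh$ to the singular values of $t\xi$. Let
$$
b(Z,Y)=\log\det(1-Y^TZ)-\frac12\log\det(1-Z^TZ)-\frac12\log\det(1-Y^TY).
$$

\begin{lemma}\label{lem:kernel}
The function $b$ is a smoothing of $d_1$. At the point $o$, for every $\xi\neq0$,
$$
db_Y(\xi)=-\langle\xi,Y\rangle,\qquad\nabla^2b_Y(\xi,\xi)>\frac12\big|\xi Y^T-Y\xi^T\big|^2.
$$
\end{lemma}

\proof The number $e^b$ is the absolute value of the determinant of the matrix of products, in $\R^{p,q}$, between orthonormal bases of the two planes. So $b$ is invariant. If $Y$ has singular values $\tanh\lambda_i$, then $d_1(o,Y)=\sum\lambda_i$ and $b(o,Y)=\sum\log\cosh\lambda_i$. So $b-d_1$ is bounded. Next,
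$$
b(Z(t),Y)=b(o,Y)-t\tr(Y^T\xi)+\frac{t^2}2\Big(|\xi|^2-\tr\big((Y^T\xi)^2\big)\Big)+O(t^3).
$$
This gives the differential, and shows that the first two derivatives are bounded at $o$, hence everywhere by invariance. Finally,
$$
|\xi|^2-\tr\big((Y^T\xi)^2\big)=\frac12\big|\xi Y^T-Y\xi^T\big|^2+\tr\big(\xi(1-Y^TY)\xi^T\big),
$$
and the last term is positive. \qed

\subsection{Proof of Theorem \ref{thm:sharp}}
By (\ref{eq:double}) and Proposition \ref{prop:RD}, it is enough to show that $\gd(\Gamma)\leqslant r(1+s)$ for every $s>\delta_1^\sharp(\Gamma)$. We check the hypothesis of Proposition \ref{prop:morse}. By invariance we may take $x=o$.

Let first $G=\SO(p,q)$. A probability measure $\mu$ on $X$ is a measure with bounded support on $p\times q$ matrices. Let $V$ and $N$ be the forms attached to it, and let $E$ be a subspace on which $H_{o,s,\mu}\leqslant0$. By Lemma \ref{lem:kernel}, we have $N<sV$ on $E\setminus\{0\}$. In particular $V+N$ is positive definite on $E$. Let $(\xi_a)$ be a basis of $E$ that is orthonormal for this form. Then $1\leqslant(1+s)V(\xi_a)$ for each $a$, and Lemma \ref{lem:trace} gives
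$$
\dim E\leqslant(1+s)\sum_aV(\xi_a)\leqslant q\,(1+s).
$$

Let now $G=\SL(n,\R)$. Its action on $\R^n\oplus(\R^n)^*$ embeds it in $\SO(n,n)$. In the basis formed by the vectors $e_i\pm e_i^*$, a symmetric element $\xi$ of its Lie algebra becomes $\left(\begin{smallmatrix}0&\xi\\ \xi&0\end{smallmatrix}\right)$. Thus $X$ is a totally geodesic subspace of the symmetric space of $\SO(n,n)$, on which the two distances $d_1$ agree. Its points are symmetric matrices, and $T_oX$ is the space of symmetric matrices of trace zero. We restrict $b$ to $X$ and repeat the previous argument with Lemma \ref{lem:traceless}. This gives $\dim E\leqslant(n-1)(1+s)$. \qed

\subsection{Lower bounds for entropy}
For a discrete subgroup $\Gamma$ of $\SO(p,q)$, we call {\em entropy} the number
$$
h(\Gamma)=\limsup_{R\to\infty}\frac1R\log\#\{\gamma\in\Gamma:\ \log\sigma_1(\gamma)\leqslant R\}.
$$

\begin{corollary}\label{cor:entropy}
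An Anosov subgroup of $\SO(p,q)$ of virtual cohomological dimension $m$ satisfies
$$
h(\Gamma)\geqslant\delta_1(\Gamma)\geqslant\frac mq-1.
$$
In particular, every anti-de Sitter quasi-Fuchsian subgroup of $\SO(p,2)$ satisfies $h(\Gamma)\geqslant p/2-1$.
\end{corollary}

\proof The first inequality holds because $\log\sigma_1(\gamma)\leqslant d_1(o,\gamma o)$. For the second, apply Theorem \ref{thm:sharp} to a torsion free subgroup of finite index, which exists by Selberg's lemma and has the same exponent. Quasi-Fuchsian subgroups of $\SO(p,2)$ have virtual cohomological dimension $p$ and are Anosov \cite{BM}. \qed

For quasi-Fuchsian groups, $h$ is the pseudo-Riemannian critical exponent of Glorieux and Monclair \cite{GlM}. When $p=2$ it tends to zero along the degenerations studied by Tamburelli \cite{Tam}. The corollary excludes this behavior for every $p\geqslant3$, uniformly in the group.

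\section{Groups for which the inequalities are sharp}\label{sec:examples}

\subsection{Dimension equal to the rank}
A lattice in a maximal split torus of $G$ is isomorphic to $\Z^r$ and has critical exponent zero. So the rank cannot be replaced by a smaller number in Theorem \ref{thm:gap}, nor in the constant term of Theorem \ref{thm:sharp}.

There are also hyperbolic examples. Nie \cite{Nie} found convex projective structures on closed manifolds of dimension $m=2,3,4$ whose entropy tends to zero. Their holonomy groups lie in $\SL(m+1,\R)$, which has rank $m$.

\subsection{Products of hyperbolic lattices}
In the rest of this section $k,q\geqslant1$ are integers and $p\geqslant q(k+1)$. The group $\SO(p,q)$ contains $\SO_0(k+1,1)^q$. On the corresponding product of $q$ hyperbolic spaces, $d_1$ is the sum of the hyperbolic distances of the factors.

\begin{proposition}
Let $\Gamma$ be a product of $q$ torsion free cocompact lattices of $\SO_0(k+1,1)$. Then $\Gamma$ has rapid decay, is quasi isometrically embedded, and
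$$\delta_1(\Gamma)=k,\qquad\cd(\Gamma)=q\,(1+\delta_1(\Gamma)).$$
\end{proposition}

\proof The group is a product of hyperbolic groups, and it acts cocompactly on a totally geodesic subspace of dimension $q(k+1)$. Its Poincar\'e series for $d_1$ is the product of those of the factors, each of which has exponent $k$. \qed

\subsection{Solvable groups}
The factor $2$ in Theorem \ref{thm:sharp} cannot be lowered for general discrete groups, in any rank.

\begin{proposition}
There is a torsion free discrete polycyclic subgroup $\Gamma$ of $\SO(p,q)$ such that
$$\delta_1(\Gamma)=\frac k2,\qquad\cd(\Gamma)=q\,(1+2\delta_1(\Gamma))-1.$$
\end{proposition}

\proof Let $\mathcal O$ be the ring of integers of a totally real field of degree $q$, and let $U\simeq\Z^{q-1}$ be its group of totally positive units. The group $\Gamma=\mathcal O^k\rtimes U$ is torsion free and polycyclic, and $\cd(\Gamma)=kq+q-1$.

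We use upper half space coordinates $(x_i,e^{t_i})\in\R^k\times\R_{>0}$ on the $i$-th hyperbolic space, with $o$ given by $x=0$ and $t=0$. Through the $i$-th real embedding of the field, $\Gamma$ acts on this space by translations and dilations. The action on the product is proper. It preserves the hypersurface $\Sigma=\{\sum t_i=0\}$ and the Lebesgue measure $dx\,dt$ on $\Sigma$. The distance $\rho_i$ to the base point in the $i$-th factor is given by
\begin{equation}\label{eq:cosh}
\cosh\rho_i=\cosh t_i+\frac12e^{-t_i}|x_i|^2.
\end{equation}

For large $T$ there are at least $c\,T^{kq}$ translations in $\Gamma$ with all $|x_i|\leqslant T$, for some $c>0$. By (\ref{eq:cosh}), they move $o$ by at most $2q\log T+O(1)$. Hence $\delta_1\geqslant k/2$.

Conversely, $\#A(o,R)$ is at most a constant times the measure of the part of $\Sigma$ where $\sum\rho_i\leqslant R+1$. This part is covered by $O(R^q)$ sets of the form $\{\rho_i\leqslant n_i\text{ for all }i\}$, where the $n_i$ are positive integers with $\sum n_i\leqslant R+q+1$. On such a set, (\ref{eq:cosh}) gives $|t_i|\leqslant n_i$ and $|x_i|^2\leqslant2e^{t_i+n_i}$. Since $\sum t_i=0$, its measure is $O(R^{q-1}e^{kR/2})$. Hence $\delta_1\leqslant k/2$. \qed

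\end{document}
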